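\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\Inf}{\mathbf{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bx}{\mathbf{x}}
\DeclareMathOperator{\Log}{Log}
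\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\orbdiam}{orbdiam}
\DeclareMathOperator{\Out}{Out}

\begin{document}

\title{A Nearly Linear Bound for the Orbital Diameter of Primitive Affine Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G=VG_0$ be a primitive affine group in characteristic $p$, and let $k$ be the smallest valency of an orbital graph. Counting shows that the orbital diameter is at least $L=\log|V|/\log(k+1)$. We prove that it is at most $CL(\log 2L)^4$, with $C$ an absolute constant, whenever $G_0$ contains the scalars of $\F_p$. This includes every primitive affine group of even degree. For all other groups the bound holds with an extra factor of at most $p/2$. One logarithmic factor is necessary. As a consequence, in fixed characteristic, the bound in Waring's problem for a subgroup of $\F_q^*$ of order $q^{1/L}$ drops from exponential to nearly linear in $L$.
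\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a primitive permutation group on a finite set. Each orbit of $G$ on unordered pairs of distinct points is the edge set of an \emph{orbital graph}. These graphs are connected by Higman's criterion, and the largest of their diameters is the \emph{orbital diameter} of $G$.

This paper is about groups of affine type. Thus $G=VG_0$, where $V=V_n(p)$ is a vector space of dimension $n$ over the prime field $\F_p$ and $G_0\leq GL(V)$ is irreducible. We write $\orbdiam(G,V)$ for the orbital diameter. The orbital graphs are the Cayley graphs $\Gamma$ of $V$ with connection sets $\pm v^{G_0}$, where $v\neq0$.

There are two immediate lower bounds for the diameter of such a graph. If $\Gamma$ has valency $k$, then a ball of radius $r$ has at most $(k+1)^r$ vertices, so the diameter is at least
$$L(\Gamma)=\frac{\log|V|}{\log(k+1)}.$$
It is also at least $\ell(\Gamma)$, the largest distance in $\Gamma$ from $0$ to a point of the line $\F_pv$. We always have $\ell(\Gamma)\leq p/2$, and $\ell(\Gamma)=1$ if $G_0$ contains the group $\F_p^*$ of scalars. Let $L(G)$ and $\ell(G)$ be the maxima of these quantities over all orbital graphs.

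Liebeck, Macpherson and Tent \cite{LMT} described the infinite families of primitive groups with bounded orbital diameter, without explicit bounds. Rekv\'enyi \cite{Rek} gave explicit lower bounds for affine groups with almost quasisimple point stabilizer. Most of them come from exhibiting a short orbit and counting, that is, from $L(G)$.

The known upper bounds involve the dimension. The orbital diameter is at most $n$ if $G_0$ contains the scalars \cite[Lemma 3.1]{LMT}, and at most $9n^3$ if $p$ divides $|G_0|$ \cite{Sk}; see also \cite{MS2}. Mar\'oti and Skresanov \cite{MS} proved a bound $f(n)^{\log|V|/\log|G_0|}$ for $G_0\neq1$. For cyclic $G_0$, a theorem of Cochrane and Cipra \cite{CC} gives a bound that is free of $n$ but exponential in $L(G)$. We know of no bound in the literature that is polynomial in $L(G)$, even for $p=2$ and $G_0$ cyclic.

So it is natural to ask how close the counting bound is to the truth. For conjugacy classes of finite simple groups, Liebeck and Shalev \cite{LS} showed that it is correct up to a constant factor. We prove an analogue for orbits of irreducible linear groups. Throughout, $c$ and $C$ denote positive absolute constants, and $\Log x=\log(x+2)$.

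\subsection{The Orbital Diameter}
Our main result is the following.

\begin{theorem}\label{main}
Let $G=VG_0$ be a primitive affine group, and put $L=L(G)$ and $\ell=\ell(G)$. Then
$$\max(L,\ell)\leq\orbdiam(G,V)\leq C\,\ell\,L\,(\Log L)^3\Log\Log L.$$
\end{theorem}

\begin{corollary}\label{scalars}
If $G_0$ contains $\F_p^*$, or if $p$ is fixed, then $\orbdiam(G,V)=L^{1+o(1)}$ as $L\to\infty$. In the first case this is uniform in $p$.
\end{corollary}

For these groups, then, the length of the shortest orbit determines the orbital diameter up to a polylogarithmic factor. In particular, the method of \cite{Rek} applied to a shortest orbit loses no more than this factor. The symmetric groups show that one factor $\log L$ is needed (Example \ref{exsym}). There are also groups with $\ell$ and $L$ both large whose orbital diameter has order $\ell L$ (Example \ref{exwreath}).

\subsection{Individual Orbital Graphs}
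The diameter of a single orbital graph cannot be bounded in terms of $L(\Gamma)$ and $\ell(\Gamma)$ alone (Example \ref{excover}). However, a power of $\log n$ is all that has to be added.

\begin{theorem}\label{single}
Let $\Gamma$ be an orbital graph of a primitive affine group on $V_n(p)$, and put $L=L(\Gamma)$ and $\ell=\ell(\Gamma)$. Then
$$\max(L,\ell)\leq\diam\Gamma\leq C\,\ell\,L\,(\Log L)(\Log n)^2\Log\Log n.$$
\end{theorem}

\subsection{Sums of Invariant Sets}
Both theorems come from a result on sumsets. We write $N\cO$ for the sum of $N$ copies of a set $\cO$.

\begin{hypothesis}\label{hyp}
Let $V=V_n(p)$ with $|V|>2$, and let $G_0\leq GL(V)$ be irreducible and contain $\F_p^*$. Let $\cO$ be a $G_0$-invariant subset of $V$ with $0\in\cO$ and $|\cO|>1$. Let $m^*$ be the length of a shortest orbit of $G_0$ on the non-zero vectors of the dual space $V^*$. Put
$$L=\frac{\log|V|}{\log|\cO|},\qquad L^*=\frac{\log|V|}{\log m^*}.$$
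\end{hypothesis}

Here $m^*\geq\max(2,p-1)$, so $1\leq L^*\leq2n$.

\begin{theorem}\label{sums}
Assume Hypothesis \ref{hyp}.
\begin{enumerate}[(i)]
\item There is an $N\leq8L\log(2L)$ such that $|N\cO|\geq|V|^{c}$.
\item There is an $N\leq C\,L\,(\Log L)(\Log L^*)^2\Log\Log L^*$ such that $N\cO=V$.
\end{enumerate}
\end{theorem}

Part (i) is best possible apart from the constants. Part (ii) applies to Waring's problem in finite fields.

\begin{corollary}\label{waring}
Let $q$ be a power of $p$, and let $A\neq1$ be a subgroup of $\F_q^*$ of order $q^{1/L}$ which generates $\F_q$ additively. Then every element of $\F_q$ is a sum of at most
$$C\,w\,L\,(\Log L)^3\Log\Log L$$
elements of $A$, where $w=1$ if $\F_p^*\leq A$ and $w=p-1$ otherwise.
\end{corollary}

The bound of \cite{CC}, which holds in every characteristic, is of order $4^L$.

\begin{remark}
Two questions remain open. First, we do not determine $\ell(G)$ when $p$ is large and $G_0$ contains few scalars. For $n=1$ this is Waring's problem modulo $p$, on which our results say nothing. Second, we do not know whether the upper bound in Theorem \ref{main} can be lowered to $C\ell L\Log L$.
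\end{remark}

\subsection{Methods}
We study the entropy of random linear combinations of a tuple of random vectors. As more combinations are revealed, the conditional entropy of the next one decreases. Where it decreases slowly, the next combination is close to uniform on a coset of a subspace (Section \ref{secrandom}). We use this for the first few combinations to prove Theorem \ref{sums}(i) in Section \ref{secgrowth}, and for the last few to prove part (ii) in Section \ref{seccompletion}. Section \ref{secdual} bounds $L^*$ in terms of the shortest orbit on $V$. This step is needed only for Theorem \ref{main}, and it is our only use of the classification of finite simple groups.

Section \ref{secrandom} builds on the proof of the polynomial Freiman--Ruzsa conjecture by Gowers, Green, Manners and Tao \cite{GGMT,GGMT2}. Their constant depends on $p$, so we prove the version that we need. Sequences of conditional entropies of linear combinations are familiar from polar codes \cite{Ar}, and were combined with \cite{GGMT} in \cite{ASSV}. The closest results on sums of sets with large doubling are those of Cohen and Zakharov \cite{CZ} and Park \cite{Park}, who work over $\F_2$. Jezernik and \v{S}penko \cite{JS} solved the corresponding covering problem, up to a logarithm, for translates of a subspace in a complex representation.

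\section{Preliminary Results}

\subsection{Entropy}
Let $V=V_n(p)$. All random variables take finitely many values. Entropy $\Ent$ and mutual information $\Inf$ are taken to base $p$. A subspace $U$ also stands for the uniform distribution on $U$, so $\Ent(U)=\dim U$. For independent $V$-valued variables $A$ and $B$, the \emph{Ruzsa distance} is
$$d[A;B]=\Ent(A-B)-\tfrac12\Ent(A)-\tfrac12\Ent(B).$$
It depends only on the two distributions. The following facts are standard; see \cite{Tao} and \cite{GGMT}.

\begin{lemma}\label{facts}
\begin{enumerate}[(i)]
\item If $S$ is a function of $P$ and also a function of $P'$, then $\Ent(S)+\Ent(P,P')\leq\Ent(P)+\Ent(P')$.
\item If $A,B,B'$ are independent, then $\Ent(A+B+B')-\Ent(A+B)\leq\Ent(A+B')-\Ent(A)$.
\item The Ruzsa distance is symmetric and satisfies the triangle inequality. Moreover $|\Ent(A)-\Ent(B)|\leq2d[A;B]$.
\item If $d[A;A]=0$, then $A$ is uniform on a coset of a subspace.
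\end{enumerate}
\end{lemma}

Since $\Ent(A+U)=\Ent(A\bmod U)+\dim U$, part (iii) gives
\begin{equation}\label{near}
|\Ent(A)-\dim U|\leq2d[A;U],\qquad\Ent(A\bmod U)\leq2d[A;U].
\end{equation}

An \emph{ensemble} is a random distribution on $V$ with finitely many possible values. If $Y$ is $V$-valued and $R$ is any random variable, then the conditional distributions of $Y$ given $R$ form an ensemble $(Y\,|\,R)$, and every ensemble arises in this way. For ensembles $\cA$ and $\cB$ we choose $A$ from $\cA$ and $B$ from $\cB$ independently, and we set
$$\Ent(\cA)=\E\,\Ent(A),\qquad d[\cA;\cB]=\E\,d[A;B].$$
We write $\cA+\cB$ for the ensemble of convolutions of $A$ and $B$. By averaging, Lemma \ref{facts}(iii) and \eqref{near} hold for ensembles.

We call $\cA$ \emph{balanced} if it is unchanged when its members are dilated by any fixed element of $\F_p^*$. Signs are then irrelevant in the definition of the distance. For balanced $\cA$ we put
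$$\kappa(\cA)=d[\cA;\cA]=\Ent(\cA+\cA)-\Ent(\cA).$$

\subsection{Irreducible Linear Groups}
Irreducibility enters our entropy arguments through the next lemma. Its proof is the usual argument with minimizers of a submodular function. Over $\mathbb{C}$, part (i) corresponds to \cite[Theorem A]{JS}.

\begin{lemma}\label{semistable}
Let $G_0\leq GL(V)$ be irreducible, and let $U$ be a subspace of $V$.
\begin{enumerate}[(i)]
\item For every subspace $W$ there is a $g\in G_0$ with $\dim(U+W^g)\geq\dim U+(1-\frac{\dim U}{n})\dim W$.
\item If the distribution of $X$ is $G_0$-invariant, then $\Ent(X\bmod U)\geq(1-\frac{\dim U}{n})\Ent(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f$ be a $G_0$-invariant real function on subspaces such that
$$f(U+U')+f(U\cap U')\leq f(U)+f(U')$$
for all $U,U'$. The function
$$\tilde f(U)=f(U)-\Bigl(1-\frac{\dim U}{n}\Bigr)f(0)-\frac{\dim U}{n}f(V)$$
has the same two properties, and vanishes at $0$ and $V$. The subspaces that minimize $\tilde f$ are closed under sums. So the largest of them is $G_0$-invariant, and is therefore $0$ or $V$. Hence $\tilde f\geq0$.

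For (i), apply this to the average of $\dim(U+W^g)$ over $g\in G_0$. For (ii), apply it to $\Ent(X\bmod U)$, which satisfies the required inequality by Lemma \ref{facts}(i).
\end{proof}

We also need a form of Gowers' trick \cite{Gow}.

\begin{lemma}\label{gowers}
Assume Hypothesis \ref{hyp}, and let $B\subseteq V$ be $G_0$-invariant of size $\alpha|V|$. If $\alpha^3m^*>1$, then $3B=V$.
\end{lemma}

\begin{proof}
For $\xi\in V^*$, let $\hat\mu(\xi)$ be the average of $\exp(2\pi i\,\xi(x)/p)$ over $x\in B$. Then $\hat\mu$ is constant on $G_0$-orbits, and $\sum_\xi|\hat\mu(\xi)|^2=1/\alpha$. So $|\hat\mu(\xi)|^2\leq1/(\alpha m^*)$ for $\xi\neq0$, and
$$\sum_{\xi\neq0}|\hat\mu(\xi)|^3\leq(\alpha^3m^*)^{-1/2}<1.$$
By Fourier inversion, every vector is a sum of three elements of $B$.
\end{proof}

\section{Random Linear Combinations}\label{secrandom}

In this section we develop the tool that is used in both parts of Theorem \ref{sums}. No group is involved.

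\subsection{The Entropy Profile}
Let $\bY=(Y_1,\dots,Y_N)$ be a $V^N$-valued random variable, whose coordinates need not be independent. Let $R$ be another random variable. For $a\in\F_p^N$ write $a\cdot\bY=\sum_ia(i)Y_i$.

Choose an ordered basis $a_1,\dots,a_N$ of $\F_p^N$ uniformly at random, independently of $(\bY,R)$, and set
$$Z_j=(R,\,a_1,\dots,a_j,\,a_1\cdot\bY,\dots,a_j\cdot\bY),\qquad e_j=\Ent(a_j\cdot\bY\mid Z_{j-1},a_j).$$
We call $e_1,\dots,e_N$ the \emph{profile} of $\bY$ given $R$. It satisfies
\begin{equation}\label{profile}
n\geq e_1\geq\dots\geq e_N\geq0,\qquad e_1+\dots+e_N=\Ent(\bY\mid R).
\end{equation}
Indeed, the sum is given by the chain rule. Also $e_{j+1}\leq\Ent(a_{j+1}\cdot\bY\mid Z_{j-1},a_{j+1})=e_j$, since $a_j$ and $a_{j+1}$ can be interchanged.

Let $1\leq j<N$, and let $z$ be a value of $Z_j$. Choose $b$ uniformly from $\F_p^N\setminus\langle a_1,\dots,a_j\rangle$, and take the distribution of $b\cdot\bY$ given $Z_j=z$. This defines an ensemble $\cW_z$. It is balanced, because every non-zero multiple of $b$ has the same distribution as $b$. Moreover
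$$\E_z\,\Ent(\cW_z)=e_{j+1}.$$
The proof of the next lemma is modelled on that of the entropic Balog--Szemer\'edi--Gowers theorem \cite[Lemma A.2]{GGMT}.

\begin{lemma}\label{plateau}
For $1\leq j<N$ we have $\E_z\,\kappa(\cW_z)\leq3(e_j-e_{j+1})$.
\end{lemma}

\begin{proof}
Let $\bY'$ be a copy of $\bY$ that is conditionally independent of $\bY$ given $Z_j$. Choose $b$ and $b'$ independently and uniformly outside $\langle a_1,\dots,a_j\rangle$. Put $\Omega=(Z_{j-1},a_j,b,b')$ and
$$T=a_j\cdot\bY=a_j\cdot\bY',\qquad A=b\cdot\bY,\qquad A'=b'\cdot\bY'.$$

Given $Z_{j-1}$, the triple $(a_j,b,b')$ is independent of $\bY$, and each of $b$, $b'$, $b+a_j$, $b'-a_j$ is uniform outside $\langle a_1,\dots,a_{j-1}\rangle$. Also $(\bY',\Omega)$ has the same distribution as $(\bY,\Omega)$. Hence each of the four variables
$$A,\qquad A',\qquad A+T=(b+a_j)\cdot\bY,\qquad A'-T=(b'-a_j)\cdot\bY'$$
has conditional entropy $e_j$ given $\Omega$.

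The sum $A+A'$ is a function of $(A,A')$ and also of $(A+T,A'-T)$. Together these two pairs are equivalent to $(A,A',T)$. So Lemma \ref{facts}(i) gives
$$\Ent(A+A'\mid\Omega)+\Ent(A,A',T\mid\Omega)\leq4e_j.$$
Since $A$ and $A'$ are independent given $(\Omega,T)$, the second term equals $e_j+2e_{j+1}$. Therefore
$$\E_z\,\Ent(\cW_z+\cW_z)=\Ent(A+A'\mid\Omega,T)\leq3e_j-2e_{j+1}.$$
Subtracting $\E_z\,\Ent(\cW_z)=e_{j+1}$ completes the proof.
\end{proof}

\subsection{Balanced Ensembles with Small Doubling}
For fixed $p$, the next result follows from \cite{GGMT,GGMT2}. We need a constant that does not depend on $p$. The proof follows the scheme of \cite{GGMT}, with sums and fibres used as in \cite{Rag} to obtain slow growth, and with Lemma \ref{plateau} as the final step.

\begin{prop}\label{pfr}
There is an absolute constant $C_0\geq1$ such that every balanced ensemble $\cA$ satisfies $d[\cA;U]\leq C_0\kappa(\cA)$ for some subspace $U$.
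\end{prop}

\begin{proof}
Put $r=11$, $\epsilon=2^{-r}$, $\kappa=\kappa(\cA)$ and $h=\Ent(\cA)$. We claim that there is a balanced ensemble $\cB$ with
\begin{equation}\label{compress}
\kappa(\cB)\leq(1-\epsilon)\kappa,\qquad d[\cA;\cB]\leq105\kappa.
\end{equation}

Let $\cA_0=\cA$ and $\cA_{i+1}=\cA_i+\cA_i$, so that $\Ent(\cA_{i+1})=\Ent(\cA_i)+\kappa(\cA_i)$. Represent $\cA_i$ as $(Y\,|\,R)$, take independent copies $(Y_1,R_1),\dots,(Y_4,R_4)$, and let
$$\cF_{i+1}=(Y_1\mid Y_1+Y_2,R_1,R_2).$$
All these ensembles are balanced, and $\Ent(\cA_{i+1})+\Ent(\cF_{i+1})=2\Ent(\cA_i)$. Conditioning throughout on $R_1,\dots,R_4$, we have
\begin{align*}
2\Ent(\cA_{i+1})&=\Ent(Y_1+Y_2,\,Y_3+Y_4)\\
&\geq\Ent(Y_1+Y_2+Y_3+Y_4)+\Ent(Y_1+Y_2\mid Y_1+Y_3,\,Y_2+Y_4)\\
&=\Ent(\cA_{i+1}+\cA_{i+1})+\Ent(\cF_{i+1}+\cF_{i+1}).
\end{align*}
This gives the fibring inequality
$$\kappa(\cA_{i+1})+\kappa(\cF_{i+1})\leq2\kappa(\cA_i).$$
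By induction, if $i\leq r$ and $\kappa(\cF_t)>(1-\epsilon)\kappa$ for $1\leq t\leq i$, then
\begin{equation}\label{slow}
\kappa(\cA_i)\leq(1+(2^i-1)\epsilon)\kappa\leq2\kappa,\qquad\Ent(\cA_{i+1})\leq h+2(i+1)\kappa.
\end{equation}

\smallskip
\noindent\textbf{Case 1.} \emph{There is an $i<r$ with $\kappa(\cF_{i+1})\leq(1-\epsilon)\kappa$.}
Take the least such $i$, so that \eqref{slow} holds. Then
$$\Ent(\cA+\cF_{i+1})\leq\Ent(\cA+\cA_i)\leq h+2(i+1)\kappa,\qquad\Ent(\cF_{i+1})=\Ent(\cA_i)-\kappa(\cA_i)\geq h-2\kappa.$$
Hence $d[\cA;\cF_{i+1}]\leq(2i+3)\kappa$, and $\cB=\cF_{i+1}$ satisfies \eqref{compress}.

\smallskip
\noindent\textbf{Case 2.} \emph{There is no such $i$.}
Now \eqref{slow} holds for all $i\leq r$. Let $N=2^r$ and $M=N/2$. Take $N$ independent copies $(Y_i,R_i)$ of a pair representing $\cA$, and consider the profile of $\bY=(Y_i)$ given $R=(R_i)$.

As $\cA$ is balanced, each ensemble $(a\cdot\bY\mid R)$ is a sum of at most $N$ copies of $\cA$. So $e_1\leq\Ent(\cA_r)\leq h+2r\kappa$. By \eqref{profile} we have $Nh\leq(M-1)e_1+(M+1)e_M$, and therefore $e_M\geq h-2r\kappa$. Hence there is a $j<M$ with $e_j-e_{j+1}\leq4r\kappa/(M-1)$. For this $j$, Lemma \ref{plateau} gives
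$$\E_z\,\kappa(\cW_z)\leq\frac{132}{1023}\kappa\leq\frac\kappa6.$$
Conditioning reduces entropy, so $\E_z\,\Ent(\cA+\cW_z)$ is at most the entropy of a sum of $N+1$ copies of $\cA$. Thus
$$\E_z\,d[\cA;\cW_z]\leq\Ent(\cA_{r+1})-\tfrac12h-\tfrac12e_{j+1}\leq(3r+2)\kappa=35\kappa.$$
By Markov's inequality there is a $z$ for which both quantities are at most three times their means. Then $\cB=\cW_z$ satisfies \eqref{compress}, and the claim is proved.

\smallskip
Iterating \eqref{compress}, we obtain balanced ensembles $\cB_t$ with $\kappa(\cB_t)\to0$ and $d[\cA;\cB_t]\leq105\kappa/\epsilon$. By Markov's inequality, $\cB_t$ has a member $B_t$ with
$$d[\cA;B_t]\leq315\kappa/\epsilon,\qquad d[B_t;\cB_t]\leq3\kappa(\cB_t).$$
Then $d[B_t;B_t]\leq6\kappa(\cB_t)\to0$. The set of distributions on $V$ is compact, so the $B_t$ have a limit point $B$. By Lemma \ref{facts}(iv), $B$ is uniform on a coset of a subspace $U$, and $d[\cA;U]\leq315\kappa/\epsilon$.
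\end{proof}

Combining the last two results, we get the following.

\begin{corollary}\label{tool}
For any $(\bY,R)$ and any $1\leq j<N$, there are subspaces $U_z$, indexed by the values of $Z_j$, such that
$$\E_z\,d[\cW_z;U_z]\leq3C_0(e_j-e_{j+1}).$$
\end{corollary}

\section{Growth of Invariant Sets}\label{secgrowth}

In this section we prove Theorem \ref{sums}(i). For a $V^N$-valued random variable $\bX$, let $e(\bX)$ be the average of $\Ent(a\cdot\bX)$ over all non-zero $a\in\F_p^N$. This is the first term of the profile of $\bX$ when $R$ is constant.

The next proposition says that $e(\bX)$ can only be small if, with reasonable probability, all the coordinates lie in prescribed cosets of one small subspace. It can be viewed as an entropic version of Flanders' theorem \cite{Fl} on spaces of matrices of small rank. It is essential that the constant does not depend on $N$.

\begin{prop}\label{cosets}
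There is an absolute constant $C_1$ such that for every $V^N$-valued random variable $\bX$ there are a subspace $U\leq V$ and a point $\bx\in V^N$ with
$$\dim U-\log_p\Pr(\bX\in\bx+U^N)\leq C_1e(\bX).$$
\end{prop}

\begin{proof}
Let $J=\lceil48C_0\rceil$, $C_1=8J+16$ and $e=e(\bX)$. We use induction on $\dim V+|\mathrm{supp}\,\bX|$. If $N\leq J$ or $e=0$, then $\Ent(\bX)\leq Je$ by \eqref{profile}. In this case we take $U=0$ and let $\bx$ be a most likely value of $\bX$.

Otherwise, choose $j\leq J$ with $e_j-e_{j+1}\leq e/J$. Corollary \ref{tool} gives subspaces $U_z$ with $\E_z\,d[\cW_z;U_z]\leq e/16$. A value $z$ of $Z_j$ consists of vectors $a_1,\dots,a_j$ and values for $a_1\cdot\bX,\dots,a_j\cdot\bX$. Let $E_z$ be the event that these $j$ combinations take these values. By \eqref{near} and the chain rule,
$$\E_z\,\Ent(\cW_z\bmod U_z)\leq\frac e8,\qquad\E_z\dim U_z\leq2e,\qquad\E_z\bigl(-\log_p\Pr(E_z)\bigr)=e_1+\dots+e_j\leq Je.$$
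By Markov's inequality there is a $z$ with
$$\Ent(\cW_z\bmod U_z)\leq\frac e2,\qquad\dim U_z\leq8e,\qquad-\log_p\Pr(E_z)\leq4Je.$$

Let $\bX'$ be obtained by conditioning $\bX$ on $E_z$ and reducing each coordinate modulo $U_z$. If $a\in\langle a_1,\dots,a_j\rangle$ then $a\cdot\bX'$ is constant. For the remaining $a$, the average of $\Ent(a\cdot\bX')$ is $\Ent(\cW_z\bmod U_z)$. So $e(\bX')\leq e/2<e$. In particular, either $U_z\neq0$ or the support has become smaller, and the inductive hypothesis applies to $\bX'$.

It yields a subspace $U/U_z$ and a point of $(V/U_z)^N$, which we lift to $\bx\in V^N$. Then
$$\dim U-\log_p\Pr(\bX\in\bx+U^N)\leq8e+4Je+\tfrac12C_1e=C_1e.\qedhere$$
\end{proof}

Next we find a part of $\cO$ that is spread out inside an affine subspace. Passing to a maximizer in this way is familiar from work on sunflowers \cite{ALWZ}. Here we also have to choose the degree of spreadness, and this is where the factor $\log(2L)$ arises.

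\begin{lemma}\label{spread}
Let $\cO\subseteq V$ with $|\cO|=|V|^{1/L}>1$. Then there are $\lambda\in(0,1]$, a subspace $W$, and a random variable $X$ with values in $\cO$, such that
$$\lambda\dim W\geq\frac{n}{2L\log(2L)}$$
and $\Pr(X\in x+U)\leq|W:W\cap U|^{-\lambda}$ for every coset $x+U$ of a subspace of $V$.
\end{lemma}

\begin{proof}
For $0\leq\lambda\leq1$, let $\phi(\lambda)$ be the maximum of
$$\log_p|\cO\cap A|-\lambda\dim A$$
over the affine subspaces $A$ that meet $\cO$, and let $A_\lambda$ attain it. The function $\phi$ is piecewise linear, with $\phi(0)=n/L$ and $\phi(1)=0$. Apart from finitely many points, its derivative is $-\dim A_\lambda$. So $\int_0^1\dim A_\lambda\,d\lambda=n/L$. Since $\dim A_\lambda\leq n$, it follows that
$$\int_{1/(2L)}^1\lambda\dim A_\lambda\,\frac{d\lambda}{\lambda}\geq\frac n{2L}.$$
Hence $\lambda\dim A_\lambda\geq n/(2L\log(2L))$ for some $\lambda\in[1/(2L),1]$.

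Let $W$ be the subspace parallel to $A_\lambda$, and let $X$ be uniform on $\cO\cap A_\lambda$. The set $A'=A_\lambda\cap(x+U)$ is empty or a coset of $W\cap U$. So maximality gives $|\cO\cap A'|\leq|\cO\cap A_\lambda|\,|W:W\cap U|^{-\lambda}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sums}(i)]
Take $\lambda$, $W$ and $X$ from Lemma \ref{spread}. Put $t=\lceil n/\dim W\rceil$ and $s=\lceil1/\lambda\rceil$, and let $N=st$. Then
$$N\leq\frac{4n}{\lambda\dim W}\leq8L\log(2L).$$
By Lemma \ref{semistable}(i), any subspace of dimension less than $n/2$ gains at least $\frac12\dim W$ dimensions when a suitable translate of $W$ is added. So there are $g_1,\dots,g_t\in G_0$ with
$$\dim(W^{g_1}+\dots+W^{g_t})\geq n/2.$$

Let $\bX$ have $N$ independent coordinates, $s$ of them distributed as $X^{g_i}$ for each $i$. For every subspace $U$ and every $\bx\in V^N$,
$$-\log_p\Pr(\bX\in\bx+U^N)\geq s\lambda\sum_{i=1}^t\dim\bigl((W^{g_i}+U)/U\bigr)\geq\frac n2-\dim U.$$
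So $e(\bX)\geq n/(2C_1)$ by Proposition \ref{cosets}. On the other hand, $\cO$ is invariant under $G_0$ and under multiplication by $\F_p$. Hence every $a\cdot\bX$ takes values in $N\cO$, and $e(\bX)\leq\log_p|N\cO|$. Thus $|N\cO|\geq|V|^{1/(2C_1)}$.
\end{proof}

\section{Covering the Whole Space}\label{seccompletion}

In this section we prove Theorem \ref{sums}(ii). The main step shows that adding a well distributed random vector removes a definite proportion of the missing entropy, however little is missing.

\begin{prop}\label{contract}
Let $0<\gamma\leq1$. Let $X$ be a $V$-valued random variable whose distribution is invariant under $\F_p^*$, and suppose that
$$\Ent(X\bmod U)\geq\gamma(n-\dim U)$$
for every subspace $U$. Let $T$ be independent of $X$ with $D=n-\Ent(T)>0$, and put $s=\lceil\log_2(4n/D)\rceil$. Then
$$\Ent(T+X)-\Ent(T)\geq\frac{c\,\gamma^2D}{s\log(2s/\gamma)}.$$
\end{prop}

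\begin{proof}
Put $\delta=\Ent(T+X)-\Ent(T)=\Inf(X;T+X)$, and let
$$\eta=\frac{\gamma}{12C_0},\qquad m=\lceil\eta^{-1}\log(2s/\eta)\rceil.$$
We will show that $\delta\geq\gamma D/(4sm)$, which suffices.

We begin with two inequalities. First, let $Y$ be independent of $X$, and let $U$ be a subspace. By Lemma \ref{facts}(ii) and \eqref{near},
\begin{equation}\label{test}
\begin{split}
\Ent(Y+X)-\Ent(Y)&\geq\Ent(Y+X\bmod U)-\Ent(Y\bmod U)\\
&\geq\gamma(n-\dim U)-2d[Y;U]\\
&\geq\gamma(n-\Ent(Y))-4d[Y;U].
\end{split}
\end{equation}
Second, let $\bT=(T_1,\dots,T_N)$ consist of independent copies of $T$, independent of $X$, and let $u\in\F_p^N$. The variables $T_i+u(i)X$ are independent given $X$, and $u(i)X$ is either zero or distributed as $X$. So
\begin{equation}\label{sensitive}
\Inf\bigl(X;(T_i+u(i)X)_{i\leq N}\bigr)\leq N\delta.
\end{equation}

For a subspace $P\leq\F_p^N$ of codimension $m$, write $\bT_P=(a\cdot\bT)_{a\in P}$ and
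$$\Delta(P)=mn-\Ent(\bT\mid\bT_P).$$
Note that $0\leq\Delta(P)\leq mn$. We show that $N$ can be doubled with little loss in $\Delta(P)/N$.

\smallskip
\noindent\textbf{Claim.} \emph{If $P\leq\F_p^N$ has codimension $m$, then there is a $P'\leq\F_p^{2N}$ of codimension $m$ with}
$$\frac{\Delta(P')}{2N}\geq\Bigl(1-\frac1{2s}\Bigr)\frac{\Delta(P)}{N}-\frac{m\delta}{\gamma}.$$

Let $\bT$ now have $2N$ coordinates, and put $Q=P\oplus P\leq\F_p^{2N}$. Choose a basis $v_1,\dots,v_{2m}$ of a complement to $Q$, and use it to identify this complement with $\F_p^{2m}$. Let $\bY=(v_i\cdot\bT)_{i\leq2m}$ and $R=\bT_Q$. Let $e_1,\dots,e_{2m}$ be the profile of $\bY$ given $R$, and put $D_j=n-e_j\geq0$. By \eqref{profile} and the independence of the two halves of $\bT$,
$$D_1+\dots+D_{2m}=2mn-\Ent(\bT\mid\bT_Q)=2\Delta(P).$$

Fix $1\leq j<2m$. Given $a_1,\dots,a_j$ and $b\notin\langle a_1,\dots,a_j\rangle$, choose $u\in\F_p^{2N}$ orthogonal to $Q$ and to $a_1,\dots,a_j$, with $b\cdot u=1$. Replacing each $T_i$ by $T_i+u(i)X$ leaves $Z_j$ unchanged and adds $X$ to $b\cdot\bY$. So $(Z_j,\,b\cdot\bY+X)$ is a function of $(T_i+u(i)X)_i$, and \eqref{sensitive} gives
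$$\E_z\bigl(\Ent(\cW_z+X)-\Ent(\cW_z)\bigr)=\Inf(X;\,b\cdot\bY+X\mid Z_j,b)\leq2N\delta.$$
Now apply \eqref{test} to the members of $\cW_z$, with the subspaces $U_z$ of Corollary \ref{tool}, and average. We obtain
$$\gamma D_{j+1}-12C_0(D_{j+1}-D_j)\leq2N\delta,$$
that is, $D_j\leq(1-\eta)D_{j+1}+\eta\cdot2N\delta/\gamma$. Iterating,
$$D_j\leq(1-\eta)^{2m-j}D_{2m}+2N\delta/\gamma.$$
We have $D_{2m}\leq2\Delta(P)$ and $\eta^{-1}(1-\eta)^m\leq1/(2s)$. Hence
$$D_1+\dots+D_m\leq\frac{2\Delta(P)}{2s}+\frac{2Nm\delta}{\gamma}.$$
Finally, let $P'=Q+\langle a_1,\dots,a_m\rangle$. The expected value of $\Delta(P')$ is
$$D_{m+1}+\dots+D_{2m}=2\Delta(P)-(D_1+\dots+D_m),$$
so some choice of $a_1,\dots,a_m$ proves the claim.

\smallskip
Start with $N=m$ and $P=0$, for which $\Delta(P)/N=D$, and apply the claim $s$ times. At the end $N=2^sm$, so $\Delta(P)/N\leq n/2^s\leq D/4$. Therefore
$$\frac D4\geq\Bigl(1-\frac1{2s}\Bigr)^sD-\frac{sm\delta}{\gamma}\geq\frac D2-\frac{sm\delta}{\gamma},$$
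as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sums}(ii)]
By part (i) there are an absolute constant $\gamma\in(0,1]$ and an $N_0\leq8L\log(2L)$ such that $A=N_0\cO$ has size at least $|V|^\gamma$. Let $X$ be uniform on $A$. As $A$ is $G_0$-invariant, Lemma \ref{semistable}(ii) shows that $X$ satisfies the assumptions of Proposition \ref{contract}.

Let $S_k$ be the sum of $k$ independent copies of $X$. The quantity $n-\Ent(S_k)$ does not increase with $k$. While it lies in the interval $(2^{-i-1}n,\,2^{-i}n]$, Proposition \ref{contract} applies to $T=S_k$ with $s\leq i+3$. So it leaves this interval after $O((i+3)\log(i+3))$ steps. Summing over $0\leq i<\log_2(4L^*)$, we find
$$k=O\bigl((\Log L^*)^2\Log\Log L^*\bigr)\quad\text{with}\quad n-\Ent(S_k)\leq\frac{n}{4L^*}.$$
The set $kA$ is $G_0$-invariant and contains the support of $S_k$. Its density in $V$ is therefore at least $|V|^{-1/(4L^*)}=(m^*)^{-1/4}$. By Lemma \ref{gowers}, $3kN_0\cO=V$.
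\end{proof}

\section{Orbits on the Dual Space}\label{secdual}

In this section we show that an irreducible group with a short orbit on $V^*$ also has a fairly short orbit on $V$. We use the following consequences of the classification and of the representation theory of simple groups; see \cite[Chapter 5]{KL}.

\begin{lemma}\label{cfsg}
Let $E$ be a finite quasisimple group, $S=E/Z(E)$, and let $M$ be a faithful irreducible $\overline{\F}_pE$-module. Then $|\Out(S)|=O(\log|S|)$, and one of the following holds.
\begin{enumerate}[(i)]
\item $E$ is a quotient of a group $\tilde E$ which is alternating, or simply connected of Lie type in characteristic $p$. Every irreducible $\overline{\F}_p\tilde E$-module has its dual isomorphic to its twist by some automorphism of $\tilde E$.
\item $\log|S|=O((\log\dim M)^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bound on $|\Out(S)|$ follows from the known orders. Irreducible modules for symmetric groups are self-dual, which gives the statement on duals for alternating groups. For Lie type in characteristic $p$, the irreducible modules are highest weight modules, and the dual of such a module is either itself or its twist by a graph automorphism \cite[\S5.4]{KL}.

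Apart from finitely many groups, two cases remain. If $S$ has Lie rank $l$ over $\F_r$ with $p\nmid r$, then $\dim M\geq r^{cl}$ by \cite{LaS}, while $|S|\leq r^{Cl^2}$. If $E=2.A_r$, then $\dim M\geq2^{cr}$ by \cite{Wa}. In both cases (ii) holds.
\end{proof}

\begin{prop}\label{dual}
Let $G_0\leq GL(V)$ be irreducible, and put $\nu=\log_2|V|$. Let $m$ and $m^*$ be the lengths of the shortest orbits of $G_0$ on the non-zero vectors of $V$ and of $V^*$. Then
$$m\leq m^*\exp\bigl(C(\Log\nu)^2\bigr).$$
\end{prop}

\begin{proof}
Write $V=W_1\oplus\dots\oplus W_t$, where $G_0$ permutes the summands transitively and the stabilizer $G_1$ of $W_1$ acts on $W_1$ irreducibly and primitively. Let $m_1$ and $m_1^*$ be the corresponding orbit lengths for $G_1$ on $W_1$. Then $m\leq tm_1$. Every non-zero functional on $V$ has an image under $G_0$ that is non-zero on $W_1$, so $m^*\geq m_1^*$. As $t\leq\nu$, we may assume that $G_0$ is a primitive linear group. Every normal subgroup then acts homogeneously on $V$. Call a number \emph{small} if it is at most $\exp(O((\Log\nu)^2))$.

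Let $Z$ be a maximal abelian normal subgroup of $G_0$, and let $K=C_{G_0}(Z)$. Then $Z$ spans a field, so $Z$ is cyclic and $|G_0:K|\leq\nu$. Let $F$ be the Fitting subgroup of $K$, and let $E=E_1\cdots E_r$ be the product of the components of $K$. By the maximality of $Z$ we have $Z(F)=Z$, and hence $C_K(FE)=Z$.

The group $F$ has class at most $2$. Otherwise the last but one non-trivial term of its lower central series would be abelian and normal in $G_0$, but not contained in $Z$. Also $F$ is a $p'$-group with a faithful absolutely irreducible representation of degree at most $\nu$. This degree is $|F:Z|^{1/2}$, so $|F:Z|\leq\nu^2$. It follows that the number of automorphisms of $F$ centralizing $Z$, which is at most $|\mathrm{Aut}(F/Z)|\,|\mathrm{Hom}(F/Z,Z)|$, is small.

An absolutely irreducible constituent of $V$ for $E$ is faithful, and has the form $M_1\otimes\dots\otimes M_r$ with $\dim M_i\geq2$. So $r\leq\log_2\nu$ and $\sum_i\log\dim M_i\leq\log\nu$. Put $S_i=E_i/Z(E_i)$. Since $\log_2|S_i|\leq\nu^2$, the number
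$$|\Out(E)|\leq r!\prod_i|\Out(S_i)|$$
is small. As $C_K(FE)=Z$, we conclude that $|K:ZE|$ is small.

Let $H$ be the product of $Z$ and those $E_i$ that satisfy Lemma \ref{cfsg}(i). This is a normal subgroup of $G_0$. The other components satisfy Lemma \ref{cfsg}(ii), so the product of the corresponding $|S_i|$ is small. Hence $|G_0:H|$ is small.

Now $H$ is a quotient of the direct product $\tilde H$ of $Z$ and the relevant groups $\tilde E_i$. An absolutely irreducible constituent $M$ of $V$ for $\tilde H$ is a tensor product of modules for the factors. Using inversion on $Z$ and Lemma \ref{cfsg}(i) on the other factors, we get an automorphism $\sigma$ of $\tilde H$ with $M^*\cong M^\sigma$. The $\F_p\tilde H$-modules $V^*$ and $V^\sigma$ are homogeneous, have the same dimension, and share an absolutely irreducible constituent. So they are isomorphic, and $H$ has the same orbit lengths on $V$ as on $V^*$. In particular, some non-zero vector of $V$ has an $H$-orbit of length at most $m^*$. Thus $m\leq|G_0:H|\,m^*$.
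\end{proof}

\section{The Bounds on the Orbital Diameter}

We can now prove the remaining results of the Introduction. The lower bounds were explained there, and the case $|V|=2$ is trivial.

\begin{proof}[Proof of Theorem \ref{single}]
Let $\Gamma$ have connection set $\pm v^{G_0}$ and valency $k$. The set $\cO=\F_p\,v^{G_0}$ and the group $G_0\F_p^*$ satisfy Hypothesis \ref{hyp}, and $|\cO|\geq k+1$. Every element of $\cO$ lies within distance $\ell(\Gamma)$ of $0$. So Theorem \ref{sums}(ii) gives
\begin{equation}\label{general}
\diam\Gamma\leq C\,\ell(\Gamma)\,L(\Gamma)\,(\Log L(\Gamma))(\Log L^*)^2\Log\Log L^*,
\end{equation}
where $L^*$ refers to $G_0\F_p^*$. The result follows since $L^*\leq2n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{general} it is enough to show that $L^*=O(L^2)$. Let $k$ be the smallest valency of an orbital graph, so that $\nu=\log_2|V|=L\log_2(k+1)$. Every non-zero orbit of $G_0\F_p^*$ on $V$ has length at least $k$. By Proposition \ref{dual},
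$$\log m^*\geq\log k-C(\Log\nu)^2.$$
If $\log k\geq2C(\Log\nu)^2$, then $m^*\geq\sqrt k$ and $k\geq2$, so $L^*\leq4L$. Otherwise $\nu=O(L(\Log\nu)^2)$, and so $L^*\leq\nu=O(L^2)$.
\end{proof}

Corollary \ref{scalars} follows, because $\ell(G)=1$ in the first case and $\ell(G)\leq p/2$ in the second.

\begin{proof}[Proof of Corollary \ref{waring}]
Let $G_0=A\F_p^*$ act on $V=\F_q$ by multiplication. This action is irreducible, since $A$ spans $\F_q$. Identifying $V^*$ with $\F_q$ by the trace form, we see that $m^*=|G_0|\geq|A|$. So, for $\cO=G_0\cup\{0\}$, both parameters in Hypothesis \ref{hyp} are at most $L$. Each element of $\cO$ is a sum of at most $w$ elements of $A$. Now apply Theorem \ref{sums}(ii).
\end{proof}

We finish with three examples that limit possible improvements.

\begin{example}\label{exsym}
Let $r\geq5$ be odd, and let $G_0=S_r$ act on the fully deleted permutation module, which consists of the vectors of even weight in $\F_2^r$. The shortest non-zero orbit has length $r$, so $L=L(G)=(r-1)/\log_2(r+1)$. As in \cite{Rek}, the orbit of vectors of weight $2$ gives
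$$\orbdiam(G,V)\geq\frac{r-1}2\geq\frac12L\log_2L.$$
If $\cO$ consists of this orbit and $0$, then $N\cO$ lies in a Hamming ball of radius $2N$. So $|N\cO|\geq|V|^c$ forces $N$ to be at least a constant multiple of $r$. Hence the bound $8L\log(2L)$ in Theorem \ref{sums}(i) has the correct order.
\end{example}

\begin{example}\label{exwreath}
This example is from \cite{MS}. Let $G_0=\{\pm1\}\wr S_n$ act on $\F_p^n$, where $n<p\leq2n$ and $p$ is odd. The orbit of a basis vector gives $\ell(G)=(p-1)/2$ and $\orbdiam(G,V)\geq n(p-1)/2$. It is a shortest orbit for large $n$, so $L(G)\sim n$. Thus the product $\ell L$ in Theorem \ref{main} is needed.
\end{example}

\begin{example}\label{excover}
This is a variant of the constructions in \cite{JS}. Let $G_0=GL_2(2)\wr GL_s(2)$ act on the direct sum of $2^s-1$ copies of $\F_2^2$, indexed by the non-zero vectors of $\F_2^s$. Let $\Gamma$ correspond to the orbit of vectors whose support is the complement of a hyperplane of $\F_2^s$. Its valency is at least $3^{2^{s-1}}$, so $L(\Gamma)<3$, and $\ell(\Gamma)=1$. Any $s-1$ hyperplanes have a common non-zero vector. Hence a vector of full support is at distance at least $s\geq\log_2n-1$ from $0$. So some power of $\log n$ is needed in Theorem \ref{single}.
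\end{example}

\end{document}
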